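\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cQ}{\mathcal Q}\newcommand{\cC}{\mathcal C}
\newcommand{\fl}{\mathfrak l}\newcommand{\fe}{\mathfrak e}\newcommand{\fw}{\mathfrak w}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}\newcommand{\hgt}{\operatorname{ht}}

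\title{Expanding translates of fractal measures without self-similarity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Lambda$ be a lattice in a Lie group $L$, let $G\subset L$ be semisimple, and let $U$ be the expanding horospherical subgroup of a diagonalizable flow $a_t$ in $G$. Shah proved that $a_t\lambda x$ equidistributes in $L/\Lambda$ when $\lambda$ is an absolutely continuous measure on $U$ and $Gx$ is dense. For fractal $\lambda$ this can fail. We show that failure is exceptional for every $\lambda$ that is non-degenerate at all scales, a class which includes all absolutely friendly measures. Modulo the centralizer of $G$ and the fibres of homogeneous factors, the exceptional points have Hausdorff dimension zero for equidistribution and are countable for density. If $G$ is simple, the convolution of $\lambda$ with any non-atomic measure equidistributes from every such $x$. We also show that only countably many analytic local diffeomorphisms send a positive proportion of $\lambda$ to badly approximable vectors, and we determine which analytic self-conformal measures on the line charge the badly approximable numbers.
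\end{abstract}

\section{Introduction}

Shah \cite[Theorem 1.4]{Sh} proved that expanding translates of an absolutely continuous measure on a horospherical subgroup of a semisimple group $G\subset L$ equidistribute in $L/\Lambda$, provided the $G$-orbit of the base point is dense. Shi \cite{Shi} obtained the pointwise version. On the space of lattices such theorems describe the Diophantine behaviour of typical vectors, so one would like to have them for fractal measures.

Kleinbock, Lindenstrauss and Weiss \cite{KLW} showed that translates of friendly measures do not escape to infinity. Equidistribution is false in that generality. For instance, the numbers with partial quotients $1$ and $2$ carry an Ahlfors regular measure whose translates stay in a compact set. Apart from measures of nearly full dimension, the positive results known to us use an exact dynamical structure. They concern measures invariant under toral endomorphisms \cite{EFS}, self-similar measures and M\"obius systems \cite{SW}, and self-affine measures \cite{PSS}. Rates were obtained in \cite{KL,BHZ,Zh}. Most of these works rest on a random walk attached to the measure, following Benoist and Quint \cite{BQ1,BQ3} and Eskin and Lindenstrauss \cite{EsL}.

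\begin{question}
For a fractal measure with no such structure, at how many base points can Shah's theorem fail?
\end{question}

\begin{notation}
Throughout, $L$ is a connected Lie group, $\Lambda$ a lattice in $L$, and $\mu_L$ the invariant probability measure on $X=L/\Lambda$. Let $G$ be a connected semisimple Lie subgroup, $\{a_t\}\subset G$ a one-parameter subgroup which is $\Ad$-diagonalizable over $\RR$, and $a=a_1$. We assume that $U=\{u\in G:a^{-n}ua^n\to e\}$ lies in no proper closed normal subgroup of $G$. Let $Z$ be the identity component of the centralizer of $G$ in $L$, and let $X^*=\{x:\overline{Gx}=X\}$, which we assume non-empty. Polynomials on $U$ are taken in exponential coordinates, and $\|\varphi\|$ is the supremum over a fixed compact neighbourhood $B$ of $e$ in $U$.
\end{notation}

\begin{definition}\label{def:nd}
A probability measure $\lambda$ on $U$ is \emph{non-degenerate at all scales} if the following holds. On some standard probability space with a filtration $(\cF_n)_{n\ge0}$, with $\cF_0$ trivial, there are a random $u\in U$ of law $\lambda$ and $\cF_n$-measurable $u_n\in U$, with $u_0=e$, such that $w_n=a^nuu_n^{-1}a^{-n}$ satisfies:
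\begin{enumerate}
\item[(N1)] all the $w_n$ lie in one compact set $D\subset U$;
\item[(N2)] for all $k\in\NN$ and $\epsilon>0$ there is $c>0$ such that $\PP(|\varphi(w_n)|<c\|\varphi\|\mid\cF_n)\le\epsilon$ for every $n$ and every polynomial $\varphi$ of degree at most $k$.
\end{enumerate}
\end{definition}

One should think of $\cF_n$ as a partition into cells of size $a^{-n}Ba^n$. The condition says that magnified cells do not concentrate near subvarieties. No relation between different cells or different scales is assumed. When $a$ acts on $U=\RR^d$ by a scalar, every absolutely friendly measure qualifies (lemma~\ref{lem:friendly}). On the line this includes all Ahlfors regular measures of positive dimension.

Exceptional points are permuted by $Z$ and can be pulled back from factors of $X$, so we measure them as follows.

\begin{definition}
A \emph{factor subgroup} is a closed connected normal subgroup $J\ne L$, possibly trivial, with $J\Lambda$ closed. A \emph{$J$-tube of radius $r$} is a set $B_rB_ZJx$, where $B_r$ is the $r$-ball about $e$ in $L$ and $B_Z$ is the unit ball of $Z$. A subset of $X$ is \emph{thin} if it is a countable union of sets of the following kind: for some $J$ and every $\alpha>0$, the set can be covered by $J$-tubes of radii $r_i$ with $\sum r_i^\alpha$ arbitrarily small.
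\end{definition}

If $L=G$ is simple, then $J$ and $Z$ are trivial, and thin means of Hausdorff dimension zero.

\begin{theorem}\label{thm:main}
Let $\lambda$ be non-degenerate at all scales.
\begin{enumerate}
\item For every $x\in X^*$ outside a thin set, and every bounded continuous $f$,
\[
\lim_{t\to\infty}\int_U f(a_tux)\,d\lambda(u)=\int_X f\,d\mu_L ,
\]
and the sequence $(a^nux)_{n\ge0}$ is equidistributed for $\lambda$-almost every $u$.
\item For every $x\in X^*$ outside countably many sets $ZJy$, with $J$ a factor subgroup, the sequence $(a^nux)_{n\ge0}$ is dense for $\lambda$-almost every $u$.
\end{enumerate}
\end{theorem}

Any non-atomic randomization of the base point removes the exceptions.

\begin{theorem}\label{thm:conv}
Let $\lambda$ be non-degenerate at all scales. Let $\eta$ be a probability measure on $X^*$ with $\eta(ZJy)=0$ for all $y$ and all factor subgroups $J$. Then for every bounded continuous $f$,
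\[
\lim_{t\to\infty}\int_U\Big|\int_Xf(a_tux)\,d\eta(x)-\int_Xf\,d\mu_L\Big|\,d\lambda(u)=0 .
\]
\end{theorem}

\begin{corollary}\label{cor:G}
Let $\lambda$ be non-degenerate at all scales and let $x\in X^*$.
\begin{enumerate}
\item If $\rho$ is a probability measure on $G$ whose projection to each simple factor of $\Ad G$ has no atoms, then $a_t(\lambda*\rho)x\to\mu_L$ as $t\to\infty$.
\item If $G$ is simple, the conclusions of theorem~\ref{thm:main}(1) hold at $gx$ for all $g\in G$ outside a set of Hausdorff dimension zero. That of theorem~\ref{thm:main}(2) holds for all but countably many $g$.
\end{enumerate}
\end{corollary}

Thus Shah's theorem for the flow $a_t$ holds, at every point of $X^*$, for the convolution of any two measures that are non-degenerate at all scales, however small their dimensions.

For the Diophantine applications let $L=G=\SL_{d+1}(\RR)$, $\Lambda=\SL_{d+1}(\ZZ)$ and $a_t=\operatorname{diag}(e^{dt},e^{-t},\dots,e^{-t})$. Identify $s\in\RR^d$ with the element of $U$ whose first row is $(1,s)$. Call $s$ \emph{transitive} if $\{a_ts\Lambda:t\ge0\}$ is dense. A transitive vector is neither badly approximable \cite{Da} nor Dirichlet improvable \cite{KW}. When $d=1$, equidistribution of this trajectory implies that the continued fraction of $s$ is normal \cite{SW}. So by corollary~\ref{cor:G}, all translates of an Ahlfors regular measure, apart from a zero-dimensional set of translations, live on numbers with normal continued fractions. The countability statement extends to non-linear maps.

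\begin{theorem}\label{thm:analytic}
Let $\lambda$ be a measure on $\RR^d$ which is non-degenerate at all scales, and $\Omega$ a connected open set containing its support. For all but countably many real analytic local diffeomorphisms $h:\Omega\to\RR^d$, the vector $h(s)$ is transitive for $\lambda$-almost every $s$.
\end{theorem}

For self-conformal measures on the line the exceptions can then be identified. Simmons and Weiss \cite{SW} treated systems of M\"obius maps.

\begin{theorem}\label{thm:conformal}
Let $h_1,\dots,h_k$ be real analytic self-maps of a compact interval, with $0<|h_i'|<1$ and no common fixed point. Let $\lambda=\sum p_i(h_i)_*\lambda$ be a self-conformal probability measure, with all $p_i>0$. Then one of the following holds.
\begin{enumerate}
\item $\lambda$-almost every number is transitive. In particular, the badly approximable numbers form a $\lambda$-null set.
\item The $h_i$ are M\"obius maps, and a subgroup of finite index in the group they generate lies in $\PGL_2(\ZZ)$.
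\end{enumerate}
\end{theorem}

No separation condition is needed. The example of bounded partial quotients shows that the second case must be allowed. The next result shows that countability cannot be improved. A compact set $A\subset\RR$ with more than one point is \emph{uniformly perfect} if, for some $c>0$, it meets $\{y:cr\le|y-x|\le r\}$ whenever $x\in A$ and $0<r\le\operatorname{diam}A$.

\begin{corollary}\label{cor:sum}
Let $S\subset\RR$. There is a uniformly perfect set $A$ such that $A+S$ consists of badly approximable numbers if and only if $S$ is countable.
\end{corollary}

Our results give no rate of convergence, and we do not claim that the exceptional set in theorem~\ref{thm:main}(1) is countable.

The proof runs as follows. Magnifying $\lambda$ around a random point, as in the scenery methods of \cite{HS}, gives a sequence of random elements of $aU$ which is neither independent nor stationary (section~2). We move many points of $X$ by this one sequence. Sections~3 and~4 show that the points stay away from infinity, from singular sets, and from each other. These sections adapt the height functions of \cite{EM,BQ2,BQ3} and the linearization method of \cite{DM}. In section~5 we let the number of points grow and obtain a random measure with an infinite past. We then use the exponential drift of Benoist and Quint \cite{BQ1}. The new observation is that here the drift needs neither independence nor stationarity, once the separation estimates are uniform in time. It produces unipotent invariance, and Ratner's theorems force the random measure to be $\mu_L$. Consequently only boundedly many well separated points can be badly distributed at a given time. All the theorems are deduced from this in section~6.

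\section{Magnification and linear representations}

\begin{notation}
Fix $\lambda$ as in definition~\ref{def:nd}. The elements
\[
g_n=w_n^{-1}aw_{n-1}=a^nu_nu_{n-1}^{-1}a^{-(n-1)}
\]
are $\cF_n$-measurable and lie in a fixed compact set. For $m\le n$ put
\[
g_{m,n}=g_n\cdots g_{m+1}=w_n^{-1}a^{n-m}w_m .
\]
For a point $x$ of a $G$-space write $x_n=g_{0,n}x$, so that $a^nux=w_nx_n$.

By a \emph{process} we mean any filtration and sequence $(w_n)$, indexed by an interval of integers, such that $g_n=w_n^{-1}aw_{n-1}$ is $\cF_n$-measurable and (N1), (N2) hold with the constants of $\lambda$. We use regular conditional probabilities, so (N2) holds almost surely for all $\varphi$ at once, and also for vector-valued $\varphi$ after adjusting $c$. Conditioning on $\cF_m$ and shifting time gives another process. All constants below are uniform over processes. The letters $C$ and $\kappa$ denote positive constants which may change from line to line.
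\end{notation}

For a finite dimensional representation $V$ of $G$, write $V=V^G\oplus V'$ and $V'=\bigoplus_\chi V_\chi$. Here $V_\chi$ is the sum of the non-trivial irreducible subrepresentations on which the largest eigenvalue of $a$ is $e^\chi$. Write $v^G,v',v_\chi$ for the components of $v$. The first two parts of the next lemma are variants of \cite[Lemmas 5.1 and 5.2]{Sh}.

\begin{lemma}\label{lem:lin}
\begin{enumerate}
\item Every $\chi$ is positive, and uniformly in $t\ge0$ and $v\in V$,
\[
\sup_{b\in B}\|a_tbv\|\asymp|v|_t:=\max\big(\|v^G\|,\ \max_\chi e^{\chi t}\|v_\chi\|\big).
\]
\item The eigenvalues of $a$ on $(V')^U$ are greater than $1$.
\item There is $\theta_0>0$ such that for $0<\theta\le\theta_0$ and non-zero $v\in V'$,
\[
\EE(\|g_{m,n}v\|^{-\theta}\mid\cF_m)\le Ce^{-\kappa\theta(n-m)}\|v\|^{-\theta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If all eigenvalues of $a$ in a representation are at most $1$, they equal $1$, because the determinant is $1$. Then $U$, and hence $G$, acts trivially. So $\chi>0$.

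Let $P^-=\{g\in G:\{a^nga^{-n}\}_{n\ge0}\text{ is bounded}\}$. The set $P^-U$ is open in $G$, and $P^-$ preserves the sum of the eigenspaces of $a$ below any given level. If $v\in V_\chi$ and $bv$ has no component in the top eigenspace for all $b\in B$, the same therefore holds on all of $Gv$, and $v=0$. The supremum over $B$ of the size of this component is thus a norm on $V_\chi$, which gives (1). Likewise a $U$-fixed eigenvector with eigenvalue at most $1$ generates a representation with all eigenvalues at most $1$, which gives (2).

For (3), let $\chi_0$ be the least $\chi$ and let $\ell=\log(\|g_{m,m+k}v\|/\|v\|)$. Always $|\ell|\le Ck$. By (1) and (N2), applied to $b\mapsto a^kbv$, we have $\ell\ge\chi_0k-C_\epsilon$ with conditional probability at least $1-\epsilon$. Fix $\epsilon$ small and then $k$ large, so that $\EE(\ell\mid\cF_m)\ge1$. Then $\EE(e^{-\theta\ell}\mid\cF_m)\le e^{-\theta/2}$ for small $\theta$. Now iterate.
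\end{proof}

A compactly supported probability measure on $\RR^d$ is \emph{absolutely friendly} \cite{KLW} if there are $C,\alpha>0$ such that, for all $s$ in its support, $0<r\le1$, $\epsilon>0$ and affine hyperplanes $P$,
\begin{gather*}
\lambda(B(s,2r))\le C\lambda(B(s,r)),\\
\lambda\{s'\in B(s,r):\operatorname{dist}(s',P)<\epsilon r\}\le C\epsilon^\alpha\lambda(B(s,r)).
\end{gather*}

\begin{lemma}\label{lem:friendly}
If $U=\RR^d$ and conjugation by $a$ is multiplication by a scalar $\beta$, then every absolutely friendly measure is non-degenerate at all scales.
\end{lemma}

\begin{proof}
By Christ's construction \cite[Theorem 11]{Ch}, the support has nested partitions, modulo null sets, whose cells of level $n$ have diameter $O(\beta^{-n})$ and contain a relative ball of radius comparable to $\beta^{-n}$. Let these generate $\cF_n$, and let $u_n$ be the centre of the cell of $u$. By doubling, it suffices to check (N2) for the magnified restrictions of $\lambda$ to balls.

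We use induction on the degree. If $\|\varphi\|=1$, then either $|\varphi|\ge1/2$ on the ball or some partial derivative has norm bounded below. In the latter case $|\nabla\varphi|\ge c_1$ outside a set of small measure. In a ball of small radius $r$ centred at a point where $|\nabla\varphi|\ge c_1$, the set $\{|\varphi|<r^2\}$ lies within $O(r^2/c_1)$ of a hyperplane. It therefore has relative measure $O((r/c_1)^\alpha)$. A Besicovitch covering completes the proof.
\end{proof}

\section{Recurrence to compact sets}

The following function is that of Benoist and Quint \cite{BQ2}. We verify the drift inequality for our processes.

\begin{proposition}\label{prop:height}
There is a Borel function $F:X\to[1,\infty]$, finite on $X^*$ and with relatively compact sublevel sets, and there are constants $n_0,b_0$, such that
\[
\EE(F(x_{m+n_0})\mid\cF_m)\le\tfrac12F(x_m)+b_0 .
\]
Moreover $F(gx)\le c(g)F(x)$ for $g\in G$, where $c$ is continuous and $c(e)=1$.
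\end{proposition}

\begin{proof}
Let $\bar L$ be the largest semisimple quotient of $L$ with trivial centre and no compact factor. The image of $\Lambda$ is a lattice $\bar\Lambda$, and $X\to\bar L/\bar\Lambda$ is proper; see the proof of \cite[Theorem 2.2]{Sh}. We may pass to a finite cover, summing $F$ over its fibres, and we may add the functions attached to direct factors. So assume that $L=\bar L$ and that $\Lambda$ is irreducible and not cocompact.

There are representations $V_k$ of $L$, $0<k<p$, and closed discrete sets $\cC^k_x\subset V_k\setminus\{0\}$ of \emph{cusp vectors}, taken up to sign, such that $\cC^k_{gx}=g\cC^k_x$ and $x\to\infty$ exactly when the shortest cusp vector tends to $0$. In higher rank, Margulis' arithmeticity theorem maps a finite cover of $X$ properly and equivariantly into $\SL_p(\RR)/\SL_p(\ZZ)$. We then let $\cC_x^k\subset\wedge^k\RR^p$ represent the primitive sublattices of rank $k$. In rank one we take $p=2$, and by \cite{GR} we can arrange that at most one cusp vector is shorter than a fixed constant.

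Let $r>0$ be small and put $r_k=r^{k(p-k)}$. For $v\in V_k$ define
\[
\psi(v)=\min_\chi\,(r_k/\|v_\chi\|)^{\theta/\chi}\quad\text{if }\|v^G\|<r_k,\qquad\psi(v)=0\quad\text{otherwise}.
\]
Let $F_0(x)$ be the supremum of $\psi$ over the cusp vectors of $x$, and let $F=1+F_0$. Its sublevel sets are relatively compact, and the bound on $F(gx)$ is clear. If $x\in X^*$, the stabilizer of a $G$-fixed cusp vector has a closed orbit containing $Gx$, so the vector is fixed by $L$. Taking $r$ smaller than all $L$-fixed cusp vectors makes $F$ finite on $X^*$.

By lemma~\ref{lem:lin}(3) we can choose $\theta$, and then $n_0$ and $M\ge1$, independently of $r$, such that $g=g_{m,m+n_0}$ satisfies
\[
\EE(\psi(gv)\mid\cF_m)\le\psi(v)/4p,\qquad\psi(gv)\le M\psi(v).
\]

\begin{claim}
If $r$ is small and $1\le F_0(x)<\infty$, then each $\cC_x^k$ contains at most one vector with $\psi(v)\ge F_0(x)/4M$.
\end{claim}

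Suppose that $v_1,v_2$ are two such vectors, and define $t>0$ by $e^{\theta t}=2F_0(x)$. Then $|v_i|_t\le Cr_k$, with $C$ independent of $r$. In rank one this is already impossible.

In higher rank, let $v_-$ and $v_+$ represent the intersection and the primitive hull of the sum, of ranks $k-j$ and $k+j$ with $j\ge1$. For every $g$ we have $\|gv_-\|\,\|gv_+\|\le\|gv_1\|\,\|gv_2\|$. For polynomials of bounded degree, the supremum of a product is comparable to the product of the suprema. So lemma~\ref{lem:lin}(1) gives
\[
|v_-|_t\,|v_+|_t\le Cr_k^2=Cr^{2j^2}r_{k-j}r_{k+j}.
\]
For small $r$ it follows that $|v_\pm|_t<r_{k\pm j}$ for one of the signs. That vector does not have rank $0$ or $p$, since these have norm $1=r_0=r_p$. It is thus a cusp vector with $\psi\ge e^{\theta t}>F_0(x)$, a contradiction. This proves the claim.

When $F_0(x)\ge1$, the vectors in the claim contribute at most $F_0(x)/4$ to the conditional expectation of $F_0(gx)$, and so do all the others together. When $F_0(x)<1$ we have $F_0(gx)\le M$.
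\end{proof}

On $Y=X\times X$ put $F(x,x')=F(x)+F(x')$. Let $K=\{y\in Y:F(y)\le R\}$ with $R\ge8b_0$. Outside $K$ the expectation of $F$ contracts by a factor $3/4$ in $n_0$ steps. Iteration gives
\begin{align}
\EE(F(y_n)\mid\cF_m)&\le Ce^{-\kappa(n-m)}F(y_m)+C,\label{eq:F}\\
\PP(y_t\notin K\text{ for }m<t<m+\ell\mid\cF_m)&\le Ce^{-\kappa\ell}F(y_m),\label{eq:exc}
\end{align}
with constants independent of $R$.

\section{Trajectories near singular sets}

Let $\cH$ be the class of closed connected subgroups $H$ of $L$ such that $H\cap\Lambda$ is a lattice in $H$ and the subgroup generated by the $\Ad$-unipotent one-parameter subgroups of $H$ is ergodic on $H\Lambda/\Lambda$. Let $\fl$ be the Lie algebra of $L$, and let $\mathbf p_H\in\wedge^{\dim H}\fl$ be a non-zero vector representing the Lie algebra of $H$.

\begin{theorem}[Ratner \cite{R1,R2}; Dani and Margulis {\cite[Theorem 3.4]{DM}}]\label{thm:Ratner}
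The class $\cH$ is countable, and $\Lambda\mathbf p_H$ is closed and discrete for $H\in\cH$. If $W$ is a connected $\Ad$-unipotent subgroup and $x=g\Lambda$, then $\overline{Wx}=gH\Lambda/\Lambda$ for some $H\in\cH$ with $W\subset gHg^{-1}$. Every ergodic $W$-invariant probability measure is the homogeneous measure on such an orbit closure.
\end{theorem}

Let $\cJ$ be the smallest family of factor subgroups which contains $\{e\}$ and, along with $J$, contains the preimage of every proper normal member of the class $\cH$ of $L/J$. It is countable. Write $X_J=L/J\Lambda$. Since $G$ is semisimple, $Z$ maps onto the connected centralizer of $G$ in $L/J$.

\begin{definition}
A \emph{marking} consists of a normed representation $V$ of $G$ with $V^G=0$ and sets $S_y\subset V$, $y\in Y$, with the following properties:
\begin{enumerate}
\item $S_{gy}=gS_y$ for $g\in G$;
\item the number of vectors of norm at most $1$ in $S_y$ is bounded on compact subsets of $Y$;
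\item the \emph{depth} $\delta(y)=\min(1,\inf_{v\in S_y}\|v\|)$ is upper semicontinuous.
\end{enumerate}
\end{definition}

We use two kinds of marking.

\emph{Pair markings.} For an open ball $B'$ of integer radius about $e$ in $Z$, let
\[
S_{(x,x')}=\{v\in\fl':x'\in\exp(v)B'x\}.
\]
Scale the norm so that $(v,z)\mapsto\exp(v)z$ is a diffeomorphism of $\{\|v\|<2\}\times Z$ onto an open set. The depth is positive unless $x'\in Zx$.

\emph{Singular markings.} For $H\in\cH$ not normal in $L$, and $R\in\NN$, let
\[
S_{(g\Lambda,x')}=\{v':v\in g\Lambda\mathbf p_H,\ \|v^G\|<R\}.
\]
The depth is positive when $g\Lambda\in X^*$. Indeed, if $G$ fixed such a $v$, the stabilizer of $v$ would have a closed orbit containing $Gg\Lambda$. It would then be $L$, and $H$ would be normal.

Form these markings for every $X_J$, $J\in\cJ$, pull them back to $Y$, and enumerate them. Let $\delta_i$ be the minimum of the first $i$ depths. It is the depth of a marking in the direct sum of the representations.

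\begin{proposition}\label{prop:avoid}
For each $i$ there are $r_i>0$, a compact set $Y_i\subset\{\delta_i\ge r_i\}$, and $C,\kappa>0$, such that for all $y\in Y$ and $0\le m\le n$,
\[
\EE\big(\PP(y_n\notin Y_i\mid\cF_m)-2^{-i-2}\big)_+\le C\,\frac{F(y)}{\delta_i(y)}\,e^{-\kappa(n-m)} .
\]
\end{proposition}

\begin{proof}
Choose $K=\{F\le R\}$ with $R$ so large that \eqref{eq:F} gives
\[
\PP(y_n\notin K\mid\cF_m)\le2^{-i-3}+Ce^{-\kappa(n-m)}F(y_m).
\]
Note that $\EE F(y_m)\le CF(y)$. We shall take $Y_i=\overline K\cap\{\delta_i\ge r\}$ for a small $r<1$. Let $M$ bound the norms of the $g_n^{\pm1}$ on $V$.

Suppose that $y_n\in K$ and that $v\in S_{y_n}$ has $\|v\|<r$. Put $v_t=g_{t,n}^{-1}v\in S_{y_t}$. Let $s'$ be the earliest visit to $K$ such that $\|v_t\|\le1$ at every visit $t\in[s',n]$. If there is an earlier visit, let $s$ be the last one before $s'$. Then $\|v_s\|>1$, so $\|v_{s'}\|\ge M^{-(s'-s)}$. Let $A_s$ be the event that $y_s\in K$, that the next visit $s'$ is at most $n$, and that some vector of $S_{y_{s'}}$ with norm in $[M^{-(s'-s)},1]$ is carried by $g_{s',n}$ to a vector of norm less than $r$.

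The number of candidate vectors at time $s'$ is bounded. By \eqref{eq:exc}, lemma~\ref{lem:lin}(3) and Markov's inequality,
\[
\PP(A_s\mid\cF_s)\le C\sum_{\ell=1}^{n-s}e^{-\kappa\ell}(rM^\ell)^\theta e^{-\kappa\theta(n-s-\ell)}\le Cr^\theta e^{-\kappa\theta(n-s)},
\]
once $\theta\le1$ is fixed small enough.

If instead $s'$ is the first visit to $K$, then $\|v_{s'}\|\ge\delta_i(y)M^{-s'}$. The same computation bounds the probability of this event $A$ by $CF(y)\delta_i(y)^{-\theta}e^{-\kappa\theta n}$.

Therefore
\[
\PP(y_n\in K,\ \delta_i(y_n)<r\mid\cF_m)\le Cr^\theta+\sum_{s<m}\PP(A_s\mid\cF_m)+\PP(A\mid\cF_m).
\]
Choose $r$ with $Cr^\theta\le2^{-i-3}$. The remaining terms have expectation at most $CF(y)\delta_i(y)^{-1}e^{-\kappa\theta(n-m)}$.
\end{proof}

\section{Random measures with an infinite past}

\begin{theorem}\label{thm:rigid}
Consider a process indexed by $n\le0$, and $\cF_n$-measurable probability measures $\nu_n$ on $X$ with $\nu_n=g_n\nu_{n-1}$. Suppose that
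\begin{equation}\label{eq:good}
\EE(\nu_n\otimes\nu_n)(Y_i)\ge1-2^{-i}
\end{equation}
for all $i\ge1$ and $n\le0$. Then $\nu_0=\mu_L$ almost surely.
\end{theorem}

By lemma~\ref{lem:lin}(2), $\fe=(\fl')^U$ is the expanded part of the subalgebra $\fl^U=\fl^G\oplus\fe$. So $E=\exp\fe$ is a simply connected $\Ad$-unipotent group. It is centralized by $U$ and contracted by $a^{-1}$.

We recall leafwise measures \cite[Theorem 6.3]{EiL}. Let $E$ act on a locally compact second countable space, freely almost everywhere for a probability measure $\nu$. For almost every $x$ there is a Radon measure $\sigma_x$ on $E$, unique up to scalars, which describes the conditional measures of $\nu$ on bounded pieces of $Ex\cong E$. Its support contains the identity. Moreover $\sigma_{zx}\cdot z\propto\sigma_x$ whenever $z\in E$ and both $x$ and $zx$ lie in a fixed conull set. Here $\sigma\cdot z$ is the right translate. We regard the $\sigma_x$ as classes modulo scalars, with the vague topology.

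Let $\fw_x$ be the Lie algebra of $\{z\in E:\sigma_x\cdot z\propto\sigma_x\}$, and let $W_x=\exp\fw_x$. The following is a variant of \cite[Proposition 4.3]{BQ1}.

\begin{lemma}\label{lem:leaf}
The conditional measures of $\nu$ on the fibres of $x\mapsto\fw_x$ are invariant under the corresponding groups $W_x$.
\end{lemma}

\begin{proof}
Extend $\sigma$ to the orbits of the conull set by the translation rule. Write $\sigma_x\cdot z=\chi_x(z)\sigma_x$ for $z\in W_x$. The pair $(W_{zx},\chi_{zx})$ is the conjugate of $(W_x,\chi_x)$ by $z$, so it is constant on $W_xx$.

Choose a Borel function $\fw\mapsto\xi(\fw)\in\fw$, and put $Tx=\exp(\xi(\fw_x))x$. The measure $\sigma_x$ is an integral of measures on the cosets $zW_x$, each of which is Haar measure times a multiple of $\chi_x^{-1}$. The map $T$ acts on each coset by a translation, and $W_x$ is unimodular. Hence $T$ multiplies every leafwise measure, and therefore $\nu$, by the $T$-invariant function $x\mapsto\chi_x(\exp\xi(\fw_x))^{-1}$. Since $\nu$ is finite, this function equals $1$ almost everywhere. So $T$ preserves both $\nu$ and $\fw_x$. Finally use countably many $\xi$ whose values are dense in each $\fw$.
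\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:rigid}]
The argument below applies equally to each $X_J$. By induction on dimension we may thus assume that $\nu_0$ projects to Haar measure on $X_J$ for every non-trivial $J\in\cJ$.

Choose a sample $\omega$ of the process and then a point $x$ with law $\nu_0(\omega)$. Put $x_n=g_{n,0}^{-1}x$. Given $\omega$, the point $x_n$ has law $\nu_n$. Hence $x_n$ and $\omega$ are conditionally independent given $\cF_n$.

The $\sigma$-algebras $\cQ_n=\cF_n\vee\sigma(x_n)$ decrease as $n\to-\infty$. The conditional law of $(\omega,x)$ given $\cQ_n$ is obtained by \emph{resampling}: draw $\tilde\omega$ from $\PP(\cdot\mid\cF_n)(\omega)$ and replace $x$ by $qx$, where
\begin{equation}\label{eq:q}
q=\tilde g_{n,0}\,g_{n,0}^{-1}=\tilde w_0^{-1}a^{|n|}\tilde w_nw_n^{-1}a^{-|n|}w_0\in U .
\end{equation}
Note that $\tilde\nu_0=q\nu_0$.

If a non-trivial element of $E$ fixes $x$, then $x_n\to\infty$ as $n\to-\infty$. By \eqref{eq:good} this has probability zero. So leafwise measures $\sigma(\nu_0,x)$ along $E$ are defined. They are Borel in the pair, as one sees by letting $E$ act on the second coordinate of $\mathcal M\times X$, where $\mathcal M$ is the compact space of measures of mass at most $1$. Since $q$ centralizes $E$, uniqueness of leafwise measures gives
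\begin{equation}\label{eq:same}
\sigma(\tilde\nu_0,qx)=\sigma(\nu_0,x)
\end{equation}
for almost every $(\omega,x)$, every $n$, and almost every $\tilde\omega$.

\begin{claim}\label{cl:trans}
There is a neighbourhood $O$ of $0$ in $\fl^U$ such that $\nu_0(\exp(O)x)=0$ almost surely.
\end{claim}

For small $O$ we have $\exp O\subset\exp(O')B_Z$ with $O'\subset\fe$ bounded. If $x'\in\exp(O)x$, then $x_n'\in\exp(a^nO')B_Zx_n$, and $a^nO'$ shrinks to $0$ as $n\to-\infty$. So for each large $i$, we have $\delta_i(x_n,x_n')<r_i$ for all such pairs once $|n|$ is large. By \eqref{eq:good}, these pairs have expected $\nu_0\otimes\nu_0$-measure at most $2^{-i}$. This proves the claim.

\begin{claim}\label{cl:drift}
Almost surely the group $W=W(\nu_0,x)$ is non-trivial.
\end{claim}

Given $\gamma>0$, choose a compact set $\cK\subset\mathcal M\times X$ of probability at least $1-\gamma$ on which $\sigma$ is continuous and obeys the translation rule. Let $\cK'$ be the set of $(\omega,x)$ such that $(\nu_0,x)\in\cK$ and, for every $n$, equation \eqref{eq:same} holds almost surely and $(\tilde\nu_0,qx)\in\cK$ with probability at least $3/4$. By Doob's maximal inequality, $\cK'$ has probability at least $1-5\gamma$.

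For almost every $(\omega,x)\in\cK'$, the point $x$ lies in the support of the restriction of $\nu_0$ to the fibre of $\cK'$. By claim~\ref{cl:trans}, there are then vectors $v\notin\fl^U$ tending to $0$ with $(\omega,\exp(v)x)\in\cK'$. For such a $v$ put
\[
\Phi_k=\sup_{b\in B}\|a^kba^{-k}w_0v\| .
\]
We have $\Phi_0\le C\|v\|$. Also $\Phi_{k+1}\le C\Phi_k$, by equivalence of norms on polynomials. Finally $\Phi_k\to\infty$, because $v$ is not fixed by $U$. Fix $\rho>0$ and let $k$ be least with $\Phi_k\ge\rho$. Then $\Phi_k\le C\rho$, and $k\to\infty$ as $v\to0$.

Resample at time $n=-k$. By \eqref{eq:q},
\[
qv=\tilde w_0^{-1}\varphi(\tilde w_n),\qquad\varphi(b)=a^kbw_n^{-1}a^{-k}w_0v,
\]
and $\|\varphi\|\asymp\Phi_k$. By (N2), with probability at least $3/4$ we have $c\rho\le\|qv\|\le C\rho$, with $c,C$ independent of $v$ and $\rho$. We can therefore choose $\tilde\omega$ so that this holds, both $(\tilde\nu_0,qx)$ and $(\tilde\nu_0,\exp(qv)qx)$ lie in $\cK$, and \eqref{eq:same} holds for both $x$ and $\exp(v)x$.

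Let $v\to0$ along a subsequence on which $qv\to v_\infty$ and $(\tilde\nu_0,qx)\to(\nu_\infty,x_\infty)$. For $b_0\in U$ we have $b_0\varphi(b)=\varphi((a^{-k}b_0a^k)b)$ and $a^{-k}b_0a^k\to e$. Since $\varphi$ stays bounded, $v_\infty$ is fixed by $U$. Its $\fl^G$-component is $\lim v^G=0$. Hence $v_\infty\in\fe$. By continuity on $\cK$,
\[
\sigma(\nu_\infty,x_\infty)=\sigma(\nu_0,x)=\sigma(\nu_\infty,\exp(v_\infty)x_\infty).
\]
By the translation rule, $\exp(v_\infty)$ stabilizes the class of $\sigma(\nu_0,x)$. As $c\rho\le\|v_\infty\|\le C\rho$ and $\rho$ is arbitrary, the stabilizer is not discrete. Letting $\gamma\to0$ proves the claim.

Fix a representative of each $\Lambda$-conjugacy class in $\cH$. By theorem~\ref{thm:Ratner} we can write $x=g\Lambda$ and $\overline{Wx}=gH\Lambda/\Lambda$, for a unique representative $H$ of positive dimension. Call $H$ the \emph{type} of $(\omega,x)$. The vector $\mathbf p=g\mathbf p_H$ is determined up to sign, because an element of $\Lambda$ normalizing $H$ preserves the volume of $H\Lambda/\Lambda$.

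\begin{claim}\label{cl:normal}
Almost surely the type is normal in $L$.
\end{claim}

Resampling does not change $W$, by \eqref{eq:same}, and $q$ centralizes $W$. So it preserves the type and replaces $\mathbf p$ by $\pm q\mathbf p$. Thus the type and $\pm\mathbf p_n=\pm g_{n,0}^{-1}\mathbf p$ are $\cQ_n$-measurable.

Fix a non-normal $H$ and $R\in\NN$. Let $A$ be the event that the type is $H$ and that $\|\mathbf p^G\|,\|\mathbf p'\|<R$. On $A$, the vector $\mathbf p_n'$ belongs to the singular marking for $(H,R)$ at $x_n$. So for large $i$, \eqref{eq:good} gives
\[
\PP(A,\ \|\mathbf p_n'\|<r_i)\le2^{-i}.
\]
On the other hand, lemma~\ref{lem:lin}(3), applied conditionally on $\cQ_n$, gives
\[
\PP(A,\ \|\mathbf p_n'\|\ge r_i)\le C(R/r_i)^\theta e^{-\kappa\theta|n|}.
\]
Letting $n\to-\infty$ and then $i\to\infty$ shows that $\PP(A)=0$. This proves the claim.

Now fix a typical $\omega$. By lemma~\ref{lem:leaf} and theorem~\ref{thm:Ratner}, $\nu_0$ is the integral of the homogeneous measures on the sets $\overline{Wx}$. By claim~\ref{cl:normal} we obtain $\nu_0=\sum_H\nu^H$, where $H$ runs over the non-trivial normal members of $\cH$ and $\nu^H$ is $H$-invariant.

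The projection of $\nu_0$ to $L/H\Lambda$ is Haar measure, by induction, or trivially if $H=L$. Hence $\nu^H=\phi_H\mu_L$ for an $H$-invariant function $0\le\phi_H\le1$. For the same reason $\int\phi_H\,d\nu_0=\int\phi_H\,d\mu_L$. Summing over $H$, the density $\phi=\sum\phi_H$ of $\nu_0$ satisfies
\[
\int\phi^2\,d\mu_L=\int\phi\,d\mu_L=1 .
\]
Therefore $\phi=1$.
\end{proof}

For $f\in C_c(X)$ define a bounded, continuous, convex function on $\mathcal M$ by
\[
\Delta(\nu)=\sup_{w\in D}|(w\nu)(f)-\mu_L(f)| .
\]

\begin{corollary}\label{cor:finite}
Given $f$ and $\epsilon>0$, there is $j\in\NN$ with the following property. Consider a process on $[-j,0]$ and adapted probability measures $\nu_n=g_n\nu_{n-1}$. If \eqref{eq:good} holds for all $i\le j$ and $-j\le n\le0$, then $\EE\Delta(\nu_0)\le\epsilon$.
\end{corollary}

\begin{proof}
Otherwise take a counterexample for each $j$. The variables $(w_n,g_n,\nu_n)$ lie in a compact metric space, so along a subsequence their joint laws converge to a law indexed by all $n\le0$. The relations between the variables persist. So does \eqref{eq:good}, since $Y_i$ is compact. In particular the limiting $\nu_n$ are probability measures.

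Let $\cF_n$ be generated by the $(g_k,\nu_k)$ with $k\le n$. If $\zeta\ge0$ is a continuous function of finitely many of these variables, the inequality
\[
\EE\big(\zeta\,1_{\{|\varphi(w_n)|<c\|\varphi\|\}}\big)\le\epsilon'\,\EE\zeta
\]
supplied by (N2) passes to the limit, because the event is open. So the limit is a process. It satisfies $\EE\Delta(\nu_0)\ge\epsilon$, contrary to theorem~\ref{thm:rigid}.
\end{proof}

\section{Proofs of the theorems}

\subsection*{Finite configurations}

Fix $f\in C_c(X)$ and $\epsilon>0$. Let $j$ be given by corollary~\ref{cor:finite}, and put $N=2^{j+1}$. For $\mathbf x=(x^1,\dots,x^N)\in X^N$ let
\[
\nu_n=\frac1N\sum_l\delta_{x_n^l},\qquad\hgt(\mathbf x)=\max_{l\ne l'}\frac{F(x^l,x^{l'})}{\delta_j(x^l,x^{l'})},
\]
where $\delta_{x_n^l}$ is the point mass. The height is finite if the points lie in $X^*$ and no two lie in a common set $ZJy$, for any of the finitely many $J$ occurring in $\delta_j$.

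\begin{proposition}\label{prop:tuple}
For $0\le m\le n$,
\begin{equation}\label{eq:tuple}
\EE\big(\EE(\Delta(\nu_n)\mid\cF_m)-\epsilon\big)_+\le C\hgt(\mathbf x)\,e^{-\kappa(n-m)} .
\end{equation}
Moreover, for $T\in\NN$,
\begin{equation}\label{eq:path}
\PP\Big(\frac1T\sum_{n=1}^T\Delta(\nu_n)>2\epsilon\Big)\le CT^{-1/4}+C\hgt(\mathbf x)\,e^{-\kappa\sqrt T}.
\end{equation}
\end{proposition}

\begin{proof}
For \eqref{eq:tuple} we may assume $n-m\ge j$. Let $i\le j$ and $n-j\le t\le n$. The pairs with $l=l'$ contribute at most $1/N\le2^{-i-1}$ to $\nu_t\otimes\nu_t$. Apply proposition~\ref{prop:avoid} and Markov's inequality to the other pairs. Outside an $\cF_m$-measurable event of probability at most $C\hgt(\mathbf x)e^{-\kappa(n-m)}$, we obtain
\[
\EE\big((\nu_t\otimes\nu_t)(Y\setminus Y_i)\mid\cF_m\big)\le2^{-i}
\]
for all these $i$ and $t$. Corollary~\ref{cor:finite}, applied to the conditioned process, gives \eqref{eq:tuple}.

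For \eqref{eq:path} let $k=\lceil\sqrt T\rceil$. The bounded variables $\Delta(\nu_n)-\EE(\Delta(\nu_n)\mid\cF_{n-k})$ are orthogonal when their indices differ by at least $k$. Their sum over $k\le n\le T$ therefore has $L^2$ norm $O(T^{3/4})$. Combine this with \eqref{eq:tuple} for $m=n-k$ and use Markov's inequality.
\end{proof}

\subsection*{Translates of fractal measures}

It suffices to treat integer times, and $f$ in a countable dense subset of $C_c(X)$ closed under change of sign.

\begin{proof}[Proof of theorem~\ref{thm:conv}]
Choose $x^1,\dots,x^N$ independently with law $\eta$. Then $\hgt(\mathbf x)<\infty$ almost surely. By convexity, $\Delta(g_{0,n}\eta)$ is at most the average of $\Delta(\nu_n)$ over $\mathbf x$. Hence \eqref{eq:tuple} with $m=0$ and dominated convergence give $\limsup_n\EE\Delta(g_{0,n}\eta)\le\epsilon$. Since $a^nu\eta=w_ng_{0,n}\eta$ and $\epsilon$ is arbitrary, the theorem follows.
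\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
Fix $f$ and $\epsilon$. Let $X_R$ be the set of $x\in X^*$ with $F(x)\le R$ at which the singular markings among the first $j$ have depth at least $1/R$. Then $X^*=\bigcup_{R\in\NN}X_R$.

Call two points \emph{$r$-separated} if the pair markings among the first $j$ have depth at least $r$ on them, in both orders. An $N$-tuple of pairwise $r$-separated points of $X_R$ has height at most $2R^2/r$. The points which are not $r$-separated from a given point lie in a bounded number of tubes of radius $O(r)$, belonging to finitely many $J$.

Let $\mathcal E_n$ be the set of $x\in X_R$ with $\int f(a^nux)\,d\lambda(u)>\mu_L(f)+2\epsilon$. Any $N$ points of $\mathcal E_n$ satisfy $\EE\Delta(\nu_n)>2\epsilon$. By \eqref{eq:tuple}, for large $n$ they cannot be pairwise $e^{-\kappa n/2}$-separated. Considering a maximal separated subset, we see that $\mathcal E_n$ is covered by $O(1)$ tubes of radius $O(e^{-\kappa n/2})$. Hence $\limsup_n\mathcal E_n$ is thin. Taking the union over $f$, $R$ and rational $\epsilon$ proves the first assertion of (1).

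Next put
\[
A_T(x)=\Big\{u:\frac1T\sum_{n=1}^Tf(a^nux)>\mu_L(f)+2\epsilon\Big\},
\]
and let $\mathcal E'_T$ be the set of $x\in X_R$ with $\lambda(A_T(x))>T^{-1/(8N)}$. Suppose that $\mathcal E_T'$ contains $M$ points which are pairwise $e^{-T^{1/3}}$-separated. By \eqref{eq:path}, any $N$ of their sets $A_T(x)$ intersect in measure $O(T^{-1/4})$. If $\zeta$ is the average of their $M$ indicator functions, then
\[
T^{-1/8}\le\Big(\int\zeta\,d\lambda\Big)^N\le\int\zeta^N\,d\lambda\le\frac{N^2}M+O(T^{-1/4}).
\]
So $M=O(T^{1/8})$. Thus $\mathcal E'_T$ is covered by $O(T^{1/8})$ tubes of radius $O(e^{-T^{1/3}})$, and $\limsup_T\mathcal E_T'$ is thin.

For $x\in X_R$ outside this set, $\lambda(A_T(x))$ is summable along $T=k^{16N}$. Consecutive terms of this sequence have ratio tending to $1$. By the Borel--Cantelli lemma, the upper limit of the Birkhoff averages is at most $\mu_L(f)+2\epsilon$ almost surely. A countable union over $f,R,\epsilon$ completes the proof of (1).

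For (2), let $O$ belong to a countable base of $X$. Take $f\ge0$ non-zero and supported in $O$, and $\epsilon=\mu_L(f)/3$. Let $A(x)$ be the set of $u$ such that $a^nux\notin O$ for all $n\ge0$. By \eqref{eq:path}, $\bigcap_lA(x^l)$ is null whenever $\hgt(\mathbf x)<\infty$.

Consider a family of points of $X^*$, no two of which lie in a common set $ZJy$ with $J$ occurring in $\delta_j$. Almost every $u$ lies in fewer than $N$ of their sets $A(x)$, so $\sum\lambda(A(x))\le N$ over the family. Taking a maximal such family inside $\{x\in X^*:\lambda(A(x))>1/k\}$ shows that this set is covered by finitely many sets $ZJy$. Take the union over $O$ and $k$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:G}]
Let $J$ be a factor subgroup. Since $Gx$ is dense, some simple factor of the Lie algebra of $G$ maps injectively to that of $L/J$. Let $g$ range over a compact subset of $G$, and suppose that $gx$ lies in a given $J$-tube $B_rB_ZJy$ with $0\le r\le1$, where $B_0=\{e\}$.

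Write $gx\in bzJy$. The image of $z^{-1}b^{-1}g$ in $L/J$ lies in a compact set and carries the image of $x$ to that of $y$. So it takes a bounded number of values. If $g_1,g_2$ give the same value, then $g_1g_2^{-1}\in B_rB_ZB_Z^{-1}B_r^{-1}J$. Hence $\Ad(g_1g_2^{-1})$ is within $O(r)$ of the identity on that simple factor.

The projections of all these $g$ to the corresponding factor of $\Ad G$ thus lie in $O(1)$ balls of radius $O(r)$. In particular, the condition $gx\in ZJy$ confines the projection to a countable set. Now (1) follows from theorem~\ref{thm:conv} with $\eta=\rho x$, and (2) follows from theorem~\ref{thm:main}.
\end{proof}

\subsection*{Analytic images}

From now on $L=G=\SL_{d+1}(\RR)$. Then $X^*=X$, and there is a single pair marking, whose depth we denote by $\delta$. We build $F$ from sublattices of $\RR^{d+1}$. By Minkowski's reduction theory, each $x$ can be written as $g\Lambda$ with $\|g\|\le CF(x)^C$. So the injectivity radius at $x$ and the depth of each singular marking are at least $C^{-1}F(x)^{-C}$.

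Call two maps $\Omega\to\RR^d$ \emph{equivalent} if they differ by left composition with a projective map in $\PGL_{d+1}(\ZZ)$. Composition with a coordinate reflection preserves transitivity, so we may consider only orientation preserving maps $h$. Let $m(s)$ be an element of the centralizer of $a$, smooth in $s$, whose action on $U$ by conjugation is $Dh(s)$. Put $\Theta_h(s)=m(s)^{-1}h(s)\in G$.

\begin{proposition}\label{prop:nonlin}
For each non-empty open $O\subset X$ there is $N$ with the following property. Let $h^1,\dots,h^N$ be pairwise inequivalent, orientation preserving, analytic local diffeomorphisms on $\Omega$. Then for $\lambda$-almost every $s$ there is an $l$ such that $a^n\Theta_{h^l}(s)\Lambda\in O$ for infinitely many $n$.
\end{proposition}

\begin{proof}
In the group $G$,
\[
\Theta_h(s)\Theta_h(s')^{-1}=m(s)^{-1}m(s')\cdot\big(s-s'+O(|s-s'|^2)\big),
\]
where the last factor is an element of $U=\RR^d$. For large $n$ we have $u_n\in\Omega$, and we put $x_n^h=a^n\Theta_h(u_n)\Lambda$. Since $|u-u_n|=O(e^{-(d+1)n})$, we get
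\begin{equation}\label{eq:pert}
x_n^h=\varepsilon_ng_nx_{n-1}^h,\qquad a^n\Theta_h(u)\Lambda=\varepsilon_n'w_nx_n^h,
\end{equation}
where $\varepsilon_n,\varepsilon_n'\in G$ are within $O(e^{-n})$ of the identity. By proposition~\ref{prop:height}, the drift inequality for $F$ holds along $x_n^h$ for large $n$, with $3/4$ in place of $1/2$. So $\EE F(x_n^h)$ is bounded, and $\log F(x_n^h)=o(n)$ almost surely.

\begin{claim}\label{cl:sep}
If $h$ and $\tilde h$ are inequivalent and $y_n=(x_n^h,x_n^{\tilde h})$, then $\log\delta(y_n)=o(n)$ almost surely.
\end{claim}

For $y=(x,x')$, all vectors of $S_y$ other than a shortest one have norm at least $C^{-1}F(x)^{-C}$. By lemma~\ref{lem:lin}(3), we can choose $\theta$ small and then a multiple $n_1$ of $n_0$ such that
\[
\EE\big(\delta(g_{m,m+n_1}y)^{-\theta}\mid\cF_m\big)\le\tfrac12\delta(y)^{-\theta}+C_1F(x).
\]
Hence $\Psi(y)=\delta(y)^{-\theta}+4C_1F(x)$ satisfies a drift inequality with factor $3/4$ for the unperturbed steps.

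The errors in \eqref{eq:pert} change $\delta$ by $O(e^{-m})$ and $F$ by a factor $1+o(1)$. So for large $m$, on the event $\Psi(y_m)\le e^{\theta m/2}$,
\[
\EE(\Psi(y_{m+n_1})\mid\cF_m)\le\tfrac45\Psi(y_m)+C .
\]
Consider only times divisible by $n_1$. Start at a time $m$ with $\Psi(y_m)\le e^{\theta m/4}$, and kill the sequence after the first $n$ with $\Psi(y_n)>e^{\theta n/2}$. The killed sequence has conditional expectation at most $e^{\theta m/4}+C$. By Markov's inequality, killing has conditional probability $O(e^{-\theta m/4})$. If there is no killing, the Borel--Cantelli lemma gives $\log\Psi(y_n)=o(n)$ almost surely. By L\'evy's zero-one law, almost surely either $\log\Psi(y_n)=o(n)$, or $\Psi(y_n)>e^{\theta n/4}$ for all large $n$. The first alternative gives the claim, at all times, by \eqref{eq:pert}.

In the second alternative $\delta(y_n)=O(e^{-n/4})$. There are then $\gamma_n\in\Lambda$ such that
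\[
a^n\Theta_{\tilde h}(u_n)\,\gamma_n\,\Theta_h(u_n)^{-1}a^{-n}
\]
is within $O(e^{-n/4})$ of the identity. The injectivity radius at $x_n^h$ is $e^{-o(n)}$, so \eqref{eq:pert} forces $\gamma_n$ to equal a fixed $\gamma$ for large $n$. By \eqref{eq:pert} again, $\Theta_{\tilde h}(u)\gamma\Theta_h(u)^{-1}\in P^-$. As $P^-$ preserves the line of the row vector $(1,0,\dots,0)$, this says that
\[
[1:\tilde h(u)]\,\gamma=[1:h(u)] .
\]
For each $\gamma$ this equation defines a proper analytic subset of $\Omega$, which is contained in countably many compact pieces $\Sigma$ of smooth hypersurfaces.

Each such $\Sigma$ is $\lambda$-null. Indeed, $\PP(u\in\Sigma\mid\cF_n)\to1$ almost surely on $\{u\in\Sigma\}$. But the magnified piece of $\Sigma$ near $u_n$ lies within $o(1)$ of a hyperplane, which contradicts (N2). So the second alternative has probability zero, and the claim follows.

Take $f\ge0$ non-zero with compact support in $O$, let $\epsilon=\mu_L(f)/2$, and let $N$ be as in proposition~\ref{prop:tuple}. Put $\mathbf x_n=(x_n^{h^l})_l$, and let $\nu_n$ be its empirical measure. By claim~\ref{cl:sep} and the bounds in terms of $F$, we have $\log\hgt(\mathbf x_n)=o(n)$ almost surely.

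Let $m=n-\lfloor\beta n\rfloor$. For a small fixed $\beta>0$, \eqref{eq:pert} shows that each point of $\mathbf x_n$ differs from the corresponding point of $g_{m,n}\mathbf x_m$ by an element of $G$ tending uniformly to $e$. Applying \eqref{eq:tuple} to the process started at time $m$, we get
\[
\limsup_n\EE(\Delta(\nu_n)\mid\cF_m)\le\epsilon\quad\text{almost surely}.
\]
Let $A_k$ be the event that $a^n\Theta_{h^l}(u)\Lambda\notin O$ for all $l$ and all $n\ge k$. On $A_k$ we have $\Delta(\nu_n)\ge2\epsilon$ for large $n$. Also $\PP(A_k\mid\cF_m)\to1$ almost surely on $A_k$. Hence $\PP(A_k)=0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:analytic}]
If $h(s)$ is not transitive, then $a^n\Theta_h(s)\Lambda$ avoids some basic open set $O$, because $m(s)$ commutes with $a$. By proposition~\ref{prop:nonlin}, for given $O$ and $k$, at most $kN$ equivalence classes contain a map for which this happens on a set of measure greater than $1/k$. Each class is countable.
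\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:conformal}]
The measure $\lambda$ has no atoms. Otherwise the atoms of maximal mass would form a finite set permuted by each $h_i$, and hence a common fixed point.

Choose letters $i_1,i_2,\dots$ independently with probabilities $p_i$. Write $h_{\mathbf i}$ for the composition along a word $\mathbf i$, and let $u=\lim h_{i_1\cdots i_k}(s_0)$. Let $\cF_n$ be generated by the shortest initial word $\mathbf i$ with $\sup|h_{\mathbf i}'|\le e^{-2n}$, and let $u_n=h_{\mathbf i}(s_0)$ for $n\ge1$. By bounded distortion, the conditional laws of $w_n$ are uniformly bi-Lipschitz images of $\lambda$. So $\lambda$ is non-degenerate at all scales. Let $\Omega$ be a slightly larger open interval, mapped into itself by each $h_i$.

Suppose that (1) fails. Then for some non-empty open $O$, the set
\[
A=\{s:a_ts\Lambda\notin O\text{ for all large }t\}
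\]
has positive measure. Here $d=1$, so we can take $m(s)$ in $\{a_t\}$, and the trajectory of $\Theta_h(s)\Lambda$ is a time shift of that of $h(s)\Lambda$. Apply proposition~\ref{prop:nonlin} to $O$, and to its mirror image for orientation reversing maps. It shows that the maps $h_{\mathbf i}$ with $\lambda(h_{\mathbf i}^{-1}A)>1/2$ fall into finitely many equivalence classes.

By martingale convergence, $\lambda(h_{i_1\cdots i_k}^{-1}A)\to1$ with positive probability. So with positive probability the Markov chain of classes $[h_{i_1\cdots i_k}]$ eventually stays in a finite set. The classes visited infinitely often by a typical such path form a finite set $\mathcal S$, closed under right composition with each $h_i$. By analyticity, right composition is injective on classes. Hence each $h_i$ permutes $\mathcal S$.

Take $[h_{\mathbf i}]\in\mathcal S$ with $\mathbf i$ non-empty. For some $k\ge1$ we have $[h_{\mathbf i}^{k+1}]=[h_{\mathbf i}]$, so $h_{\mathbf i}^k\in\PGL_2(\ZZ)$. Thus $[\mathrm{id}]\in\mathcal S$, and each $h_i$ has an iterate in $\PGL_2(\ZZ)$. In a M\"obius coordinate centred at the fixed point of $h_i$, that iterate is a linear contraction. An analytic germ commuting with a linear contraction is linear, so $h_i$ is a M\"obius map. The group generated by the $h_i$ permutes the finite set $\mathcal S$, and the stabilizer of $[\mathrm{id}]$ lies in $\PGL_2(\ZZ)$.
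\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:sum}]
Let $A$ be uniformly perfect with constant $c$, and fix $0<\rho<c/10$. For large $n$, give each chosen point $x\in A$ of level $n$ two successors: $x$ itself, and a point of $A$ at distance between $c\rho^n$ and $\rho^n$. The coin-tossing measure on the resulting Cantor subset of $A$ is Ahlfors regular, hence absolutely friendly. By theorem~\ref{thm:analytic}, only countably many translates of $A$ can consist of badly approximable numbers.

For the converse we use McMullen's absolute game \cite{McM} with parameter $1/10$. At each turn Alice deletes at most a tenth of the current interval, and Bob chooses, in what remains, an interval at least a tenth as long. McMullen showed that Alice can force the outcome into the badly approximable numbers, and that this property of sets is preserved by translations and countable intersections. So if $S$ is countable, she can force an outcome $x$ such that $x+S$ consists of badly approximable numbers.

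Against her strategy, Bob always has two replies which are a tenth as long as the current interval and are separated by at least that length. The outcomes of the resulting binary tree of games form a uniformly perfect set $A$ with the required property.
\end{proof}

\end{document}
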